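\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\fl{\varphi}
\def\Ci{C^\infty}
\def\Id{\mathrm{Id}}
\def\Ad{\mathrm{Ad}}
\def\Pol{\mathcal P}
\def\K{\mathcal K}
\def\B{\mathcal B}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\el{\mathfrak l}
\def\m{\mathfrak m}
\def\n{\mathfrak n}

\begin{document}

\title[Rigidity of periodic Lyapunov spectra]
{Rigidity of periodic Lyapunov spectra for geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed negatively curved manifolds of dimension at least three
whose closed geodesics all have proportional Lyapunov spectra, and we
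prove that every such manifold is locally symmetric. Nothing is assumed
about the topology of the manifold, the pinching of its curvature, or
the ratios of the exponents. The case when these ratios are those of a
symmetric space is a conjecture of Butler.
\end{abstract}

\maketitle

\section{Introduction}

Geodesic flows in negative curvature are the classical examples of
Anosov flows. Let $M$ be a closed connected $\Ci$ Riemannian manifold of
dimension $d+1$ with negative sectional curvature, and let $\fl^t$ be
its geodesic flow on the unit tangent bundle $SM$. The tangent bundle of
$SM$ is the sum of the flow direction and the $d$-dimensional stable and
unstable distributions $E^s$ and $E^u$. For a periodic point $p$ of
period $T$, let $\rho_1\le\dots\le\rho_d$ be the moduli of the
eigenvalues of $D_p\fl^T|_{E^u}$. The vector
$$
\chi(p)=T^{-1}(\log\rho_1,\dots,\log\rho_d)
$$
is the {\em Lyapunov spectrum} of the corresponding closed geodesic.

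If $M$ is locally symmetric with maximal curvature $-1$, then
$\chi(p)=(1,\dots,1,2,\dots,2)$ for all $p$. The number of twos is $0$,
$1$, $3$, or $7$ for the real, complex, quaternionic, and octonionic
hyperbolic spaces respectively. In this paper we ask to what extent such
periodic data characterize locally symmetric metrics.

This question was studied by Butler in dimensions at least three. In
\cite{B1} he proved that $M$ has constant curvature if every $\chi(p)$
is a multiple of $(1,\dots,1)$. In \cite{B2} he proved that $M$ is
homothetic to a closed negatively curved locally symmetric manifold $X$
if every $\chi(p)$ is a multiple of the spectrum of $X$ and, in
addition, $M$ is homotopy equivalent to $X$. He conjectured that the
homotopy equivalence is not needed \cite[Conjecture 1.4]{B2}. Without it
there is no orbit equivalence with a model flow whose regularity one
could try to improve.

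A related problem, Katok's entropy conjecture, was recently settled in
the preprint \cite{O}: $M$ is locally symmetric if its Liouville measure
has maximal entropy. This covers the case when $\chi(p)$ does not depend
on $p$ at all. Proportionality of the vectors $\chi(p)$ is a condition
of a different kind. It is preserved by smooth time changes and does not
relate the eigenvalues to the lengths, so a priori it says nothing about
the two entropies.

Our main result requires neither a model manifold nor a model spectrum.

\begin{theorem}\label{main}
Let $M$ be a closed connected negatively curved manifold of dimension at
least three. If the Lyapunov spectra of any two closed geodesics of $M$
are proportional, then $M$ is locally symmetric.
\end{theorem}

The converse is clear, and for surfaces the assumption is vacuous. A
negatively curved symmetric space is determined up to homothety by the
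ray through its spectrum, so Butler's conjecture follows.

\begin{corollary}
Let $\mathbf H$ be a negatively curved symmetric space, and let $M$ be a
closed connected negatively curved manifold of dimension at least three.
If every $\chi(p)$ is a multiple of the Lyapunov spectrum of
$\mathbf H$, then the universal cover of $M$ is homothetic to
$\mathbf H$.
\end{corollary}

Our starting point is the proof of local rigidity for toral
automorphisms by Gogolev, Kalinin, and Sadovskaya \cite{GKS}. There the
periodic data are used to make the derivative conformal on each summand
of the splitting by rates of expansion. One can then rescale by the
dynamics without distortion, and a comparison of rates forces an
invariant object to be linear. We apply these two steps to the invariant
distributions themselves instead of a conjugacy, with polynomials in
place of linear maps.

Each step meets an obstruction. Conformality can fail on summands of
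dimension three or more, as de la Llave's appendix to \cite{GKS} shows,
and the comparison gives nothing when the two rates coincide. We show
that either failure would produce an isotropic subbundle symmetric under
reversal of geodesics, and that such a subbundle cannot exist.

Several other ideas in the proof have predecessors. The construction of
the splitting follows DeWitt and Gogolev \cite{DG}, and the use of the
invariance principle follows \cite{KS,B1}. Holonomy groups were
restricted through the topology of spheres by Brin and Gromov
\cite{BrG}. The functions $\Theta_p$ below are versions of the templates
of Tsujii and Zhang \cite{TZ}. For three-dimensional flows, the
obstruction to smoothness of the splitting was studied in \cite{HK} and
extracted from periodic data in \cite{DLVY}. We do not use the results
of \cite{B2} or \cite{O}.

\section{Proof of Theorem \ref{main}}

\subsection{Notation and outline of the proof}
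We write $W^s$, $W^u$ for the strong stable and unstable foliations and
$W^{cs}$, $W^{cu}$ for the weak ones. The bundle $E=E^s\oplus E^u$ is
the kernel of the contact form, so it is smooth and carries a smooth
invariant symplectic form $\omega$. The {\em flip} $\iota(v)=-v$
satisfies $\iota\circ\fl^t=\fl^{-t}\circ\iota$. Its derivative, also
denoted by $\iota$, changes the sign of $\omega$ and interchanges $E^s$
and $E^u$. We identify nearby fibers of $E$ by symplectic maps $I$ that
depend smoothly on the two points and commute with $\iota$.

Let $\chi$ be the vector with first coordinate $1$ that is proportional
to all $\chi(p)$, and let
$$
1=\lambda_1<\lambda_2<\dots<\lambda_l
$$
be its distinct coordinates. If $l=1$, then $M$ has constant curvature
by \cite[Theorem 1.1]{B1}. From now on we assume that $l\ge2$.

The trace of the second fundamental form of unstable horospheres is a
positive H\"older function on $SM$. Its integral over a periodic orbit
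is the logarithm of the unstable Jacobian, which is the same for the
reversed orbit. We divide this function by the sum of the coordinates of
$\chi$ and average it under $\iota$. This gives a positive H\"older
function $\psi=\psi\circ\iota$, and we set
$$
\tau(v,t)=\int_0^t\psi(\fl^sv)\,ds .
$$
If $\fl^Tp=p$, the eigenvalues of $D_p\fl^T|_E$ have moduli
$e^{\pm\lambda_i\tau(p,T)}$, with multiplicities independent of $p$.

\begin{proposition}\label{splitting}
There is an invariant H\"older splitting $E=\bigoplus E_\lambda$, where
$\lambda=\pm\lambda_1,\dots,\pm\lambda_l$, with the following property.
Let $\delta$ be the operator equal to $\lambda\cdot\Id$ on $E_\lambda$,
and let $F^t_v=e^{-\tau(v,t)\delta}\circ D_v\fl^t|_E$. Then for every
$\e>0$
\begin{equation}\label{subexp}
\|F^t_v\|\le C_\e\, e^{\e|t|}\quad\text{for all }v\in SM,\ t\in\R .
\end{equation}
\end{proposition}

Comparing growth rates, we see that $\omega(E_\lambda,E_\mu)=0$ unless
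$\lambda+\mu=0$, and that $\iota E_\lambda=E_{-\lambda}$. Thus $\delta$
is a section of the bundle of Lie algebras $\g=\mathfrak{sp}(E)$, the
maps $F^t$ are symplectic, $\iota\delta=-\delta\iota$, and
$\iota F^t=F^{-t}\iota$. We write $\g_\mu$ for the $\mu$-eigenspace of
$\mathrm{ad}\,\delta$ in $\g$.

Over a fiber $S_xM\cong S^d$, the projection $\pi:SM\to M$ identifies
$E^u(v)$ with $v^\perp=T_vS^d$. Since $l\ge2$, this bundle has a
nontrivial proper subbundle. Hence its Euler class vanishes, and {\em
$d$ is odd}.

By \eqref{subexp} the cocycle $F$ is fiber bunched, so it has stable
holonomies
$$
H^s_{v,v'}=\lim_{t\to\infty}(F^t_{v'})^{-1}\circ I\circ F^t_v,
\qquad v'\in W^s(v),
$$
and similarly unstable holonomies $H^u$, see \cite{ASV,KS}. On local
leaves they are continuous in $(v,v')$ and H\"older close to $I$. The
formula shows that they preserve every H\"older $F$-invariant tensor,
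such as $\omega$ or $\delta$, and that the flip interchanges $H^s$ and
$H^u$.

\vskip.1cm
{\bf Notation.} A {\em transport} is a finite composition of maps $F^t$,
$H^s$, and $H^u$. An object defined in the fibers of $E$ is {\em
parallel} if all transports preserve it. We denote by $\K_v$ the group
of transports from $E(v)$ to itself and by $K_v$ its closure.
\vskip.1cm

By the local product structure, any two fibers are joined by a
transport, and parallel subbundles and tensors are H\"older continuous.
The next proposition is the topological part of the proof.

\begin{proposition}\label{flip}
{\em (i)} Let $W$ be a nonzero continuous subbundle of $E^u$ over a
fiber $S_xM$. Then $\omega(W(v),\iota W(-v))\ne0$ for some $v\in S_xM$.

{\em (ii)} Let $\n\subset\g$ be a parallel and flip invariant bundle of
Lie subalgebras. If $\n$ consists of nilpotent operators and
$[\delta,\n]\subset\n$, then $\n=0$.
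\end{proposition}

Its first consequence is conformality of $D\fl^t$ on each $E_\lambda$.

\begin{proposition}\label{conformal}
The groups $K_v$ are compact.
\end{proposition}

We set $L_v=K_v\exp(\R\delta)$ and denote the Lie algebra of $L_v$ by
$\el(v)$. The bundle $\el$ is parallel and flip invariant. The rescaling
argument gives the following alternative.

\begin{proposition}\label{alternative}
Either $E^s$ and $E^u$ are $\Ci$, or there exist $w>0$ and a nonzero
parallel subbundle $U\subset\g_w$ such that
\begin{equation}\label{bracket}
[U,U']\subset\el,\quad\text{where }\;
U'(v)=\iota\, U(-v)\,\iota\subset\g_{-w}(v).
\end{equation}
\end{proposition}

\begin{proposition}\label{algebra}
No nonzero parallel subbundle $U\subset\g_w$ with $w>0$ satisfies
\eqref{bracket}.
\end{proposition}

Thus $E^s$ and $E^u$ are $\Ci$. By the theorem of Benoist, Foulon, and
Labourie \cite{BFL}, a geodesic flow in negative curvature with this
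property is $\Ci$ conjugate to the geodesic flow of a closed negatively
curved locally symmetric manifold. By the theorem of Besson, Courtois,
and Gallot \cite{BCG}, in dimension at least three such a conjugacy
implies that the two manifolds are isometric. So Theorem~\ref{main}
follows from the five propositions.

\subsection{Proof of Proposition \ref{splitting}}
Let $\sigma_k$ be the sum of the $k$ largest of the numbers
$\pm\lambda_i$, counted with multiplicities. We code the flow by a
suspension over a transitive subshift of finite type \cite{Bo}. The maps
$e^{-\sigma_k\tau}\bigwedge^k D\fl^t|_E$, taken between consecutive
crossings of the section, form a H\"older matrix cocycle $\B$ over the
subshift. Its return maps at periodic points have spectral radius $1$.
By \cite[Theorem 1.3]{K1}, any such cocycle satisfies
$\|\B^n_x\|\le C_\e e^{\e n}$ for all $x$, $n\ge0$, and $\e>0$.

For a lower bound we argue as in \cite{DG}. Fix a large integer $a$.
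Given $x$ and $n\ge1$, take a periodic sequence $q$ that agrees with $x$
in the positions from $-an$ to $an$ and has a period $n'$ between $n$
and $3an$. If $a$ is large enough, H\"older continuity gives
$\|\B^n_x-\B^n_q\|\le e^{-n}$. Also
$$
1\le\|\B^{n'}_q\|\le C_\e\, e^{3a\e n}\,\|\B^n_q\| .
$$
Hence $\log\|\B^n_x\|=o(n)$ uniformly in $x$.

This holds for every $k$, so the singular values of $D_v\fl^t|_E$ are
$e^{\pm\lambda_i\tau(v,t)+o(t)}$, uniformly in $v$. A uniform
exponential gap between consecutive singular values implies a dominated
splitting of the corresponding index \cite[Theorem A]{BG}. Applying this
to $\fl^1$ and to each gap, we obtain the bundles $E_\lambda$. Dominated
splittings are H\"older continuous, and they are unique and thus flow
invariant. All singular values of $D_v\fl^t|_{E_\lambda}$ are
$e^{\lambda\tau(v,t)+o(t)}$, which gives \eqref{subexp}. \qed

\subsection{Proof of Proposition \ref{flip}}
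(i) Suppose that the pairing vanishes for all $v$, and let
$V(v)=D\pi\, W(v)\subset v^\perp$. If $0\ne a\in v^\perp$ has lifts
$a^u\in E^u(v)$ and $a^s\in E^s(v)$, then $|\omega(a^u,a^s)|$ is the sum
of the values at $a$ of the positive definite second fundamental forms
of the two horospheres. So $\omega(a^u,a^s)\neq0$. Since
$\pi\circ\iota=\pi$, it follows that $V(v)\cap V(-v)=0$ for all $v$.

Let $r$ be the rank of $V$. The spaces $V(v)\oplus V(-v)$ form a
subbundle $\bar V$ of rank $2r$ of the bundle $N$ over $\R P^d$ with
fibers $v^\perp$. As $d$ is odd, $2r\le d-1$. Let $\alpha$ generate
$H^1(\R P^d,\Z/2)$. The total Stiefel--Whitney class of $N$ is
$(1+\alpha)^{-1}$, so its top class is $\alpha^d\ne0$. Hence the top
class of $\bar V$ is nonzero and equals $\alpha^{2r}$, which remains
nonzero on $\R P^{d-1}$.

However, $V$ is trivial over a closed hemisphere, so it has a nowhere
vanishing section $a$ over the equator. Then $a(v)+a(-v)$ is a nowhere
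vanishing section of $\bar V$ over $\R P^{d-1}$, a contradiction.

(ii) Suppose that $\n\ne0$. By Engel's theorem there is a largest
$k\ge1$ such that some product of $k$ elements of $\n(v)$ is nonzero.
Let $\tilde W(v)$ be the span of the images of all such products.
Elements of $\n$ are skew with respect to $\omega$ and products of $2k$
of them vanish, so $\tilde W$ is isotropic. It is parallel and invariant
under $\iota$ and $\delta$. Hence $\tilde W(v)=W(v)\oplus\iota W(-v)$,
where $W=\tilde W\cap E^u$ is a nonzero continuous subbundle. This
contradicts (i). \qed

\subsection{Proof of Proposition \ref{conformal}}
We use the following invariance principle.

\vskip.2cm
\noindent\cite[Theorem B]{ASV} {\it Consider a fiber bunched H\"older
linear cocycle over a $C^2$ partially hyperbolic diffeomorphism that is
volume preserving, center bunched, and accessible. Suppose that its
extremal Lyapunov exponents coincide almost everywhere. Then every
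invariant probability measure on the projectivized bundle that projects
to the volume has a disintegration which is continuous and invariant
under the stable and unstable holonomies.}
\vskip.2cm

For large $T$ the map $\fl^T$ satisfies these assumptions; it is
accessible since the flow is contact \cite{KK}. By \eqref{subexp} the
theorem applies to $F^T$ and to the induced cocycles on tensor bundles.
If the measure is invariant under all $F^t$, then by continuity its
disintegration is parallel.

Fix $v$. Let $Z$ be the Zariski closure of $\K_v$ and $Z^0$ its Zariski
identity component. The cosets $hZ^0$, where $h$ runs over transports
starting at $v$, form a connected finite covering space of $SM$. Since
the fibers of $\pi$ are simply connected, this space is $SM'$ for a
finite cover $M'$ of $M$. Passing to $M'$ replaces $\K_v$ by its finite
index subgroup $\K_v\cap Z^0$. So we may assume that $Z$ is Zariski
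connected.

The Lie algebras of the unipotent radicals of the Zariski closures of
the groups $\K_{v'}$, $v'\in SM$, form a bundle to which
Proposition~\ref{flip}(ii) applies. Hence $Z$ is reductive, and $E(v)$
is a sum of irreducible $Z$-modules. Let $V$ be one of them, extended to
a parallel subbundle.

There is an $F$-invariant probability measure on the projectivization of
$V$ that projects to the Liouville measure. By the invariance principle,
$\K_v$ preserves a probability measure on the projective space of
$V(v)$. Since $Z$ is connected, $\K_v$ preserves no finite union of
nonzero proper subspaces of $V(v)$. Furstenberg's lemma
\cite[Section 3.2]{Z} now shows that the image of $\K_v$ in $PGL(V(v))$
is precompact.

Finally, by \eqref{subexp} the cocycle $|\det F^t|_V|$ has trivial
periodic data. By the Liv\v{s}ic theorem, $V$ carries an $F$-invariant
H\"older volume density, which is then parallel. So $\K_v$ acts on
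$V(v)$ with determinants $\pm1$, and hence it is bounded. \qed

\subsection{Proof of Proposition \ref{alternative}}
The bundles $E_{\le\lambda}=\bigoplus_{\mu\le\lambda}E_\mu$ form a flag
which is smooth along $W^{cs}$. We will define $w$ as the order to which
it is approximated by polynomials along $W^u$, and $U$ as the span of
the leading errors.

\vskip.1cm
{\bf Coordinates.} By Proposition \ref{conformal} there is a parallel
flip invariant metric on $E$ for which the bundles $E_\lambda$ are
orthogonal. Define $t(p)$ by $\tau(p,t(p))=1$ and let
$$
f(p)=\fl^{t(p)}(p),\qquad f_p=\fl^{t(p)}|_{W^u(p)},\qquad
A_p=D_p\fl^{t(p)}|_E .
$$
The homeomorphism $f$ is the time-one map of a time change. It satisfies
$\iota f=f^{-1}\iota$ and preserves the flip invariant probability
measure $\mathrm{vol}$ proportional to $\psi$ times the Liouville
measure. We write $p_n=f^n(p)$, and $f^n_p$, $A^n_p$ for compositions
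along this orbit. The map $A_p$ multiplies lengths by $e^\lambda$ on
$E_\lambda$, and $\Ad A_p$ multiplies them by $e^\mu$ on $\g_\mu$.

For $x=(x_1,\dots,x_l)\in E^u(p)$ with $x_i\in E_{\lambda_i}$ we set
$$
|x|=\max_i\|x_i\|^{1/\lambda_i}\quad\text{and}\quad B_r=\{x:|x|\le r\}.
$$
We give weight $\lambda_i$ to linear functions of $x_i$ and denote by
$\Pol^a$ the span of the monomials of weight less than $a$. The symbol
$O_*(r^a)$ stands for a quantity bounded, for small $r$, by
$C_\e r^{a-\e}$ for every $\e>0$. The constants are uniform in $p$ and
in all other points involved.

The contractions $f_p^{-1}$ have point spectrum, so the non-stationary
normal form theorem applies to them in its resonance form
\cite[Theorem 4.3]{K2}, see also \cite{GK}. It gives $\Ci$ coordinates
$W^u_{loc}(p)\to E^u(p)$, tangent to the identity and continuous in $p$,
in which the $i$-th component of $f_p^{\pm1}$ is a homogeneous
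polynomial of weight $\lambda_i$. We always use these coordinates, and
their flips on stable leaves. Composition with $f_p^{\pm1}$ preserves
$\Pol^a$. The $i$-th component of $f_p$ is $A_px_i$ plus a polynomial in
$x_1,\dots,x_{i-1}$, so induction on $i$ gives
\begin{equation}\label{growth}
|f^n_p(x)|\le C(1+|n|)^C e^{n}|x|\quad\text{for all }n\in\Z .
\end{equation}
Thus $|x|$ equals $e^{-n}$ up to a power of $n$, where $n$ is the number
of steps during which $f^j_p(x)$ stays in the local unstable leaf. This
number changes by a bounded amount if we move $p$ and $x$ by a fixed map
$\fl^t$, or by the local holonomy along $W^{cs}$ to another unstable
leaf. So for these maps
\begin{equation}\label{size}
\text{the image $x'$ of $x$ satisfies }\;|x'|=O_*(|x|),
\end{equation}
where $|x'|$ is measured from the image of $p$.

Consider a family of functions $J$, each defined on a ball of fixed
radius around $0$ in some $E^u(p)$ and taking values in a Banach space.
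We write $J\in\Lambda^a$ if
$$
J(x)=T(x)+O_*(|x|^a)
$$
for some polynomials $T\in\Pol^a$ with uniformly bounded coefficients.

\begin{lemma}\label{calculus}
{\em (i)} A bounded family $J$ belongs to $\Lambda^a$ if and only if its
uniform distance to $\Pol^a$ on $B_r$ is $O_*(r^a)$.

{\em (ii)} Let $J\in\Lambda^a$, and let $\Psi(x,J)$ have uniformly
bounded derivatives up to an order $k>a+2$ near $(0,J(0))$. Then
$$
\Psi(x,J(x))-D_J\Psi(0,J(0))\,J(x)\ \in\ \Lambda^{a+\min(a,1)} .
$$
\end{lemma}

\begin{proof}
(i) Choose a finite subset of $B_1$ on which interpolation by $\Pol^a$
is uniquely solvable. Let $\Pi_r$ be the interpolation operator at the
image of this set under the dilation $x_i\mapsto r^{\lambda_i}x_i$. Its
norm on $B_r$ does not depend on $r$, so the distance in question is
comparable to $\sup_{B_r}\|J-\Pi_rJ\|$. If this is $O_*(r^a)$, then the
coefficients of weight $j$ in $\Pi_rJ-\Pi_{r/2}J$ are $O_*(r^{a-j})$.
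Summing over dyadic scales we obtain $T$. The converse is clear.

(ii) Write $J=T+R$. The function $\Psi(x,T(x))$ is uniformly $C^k$ and
so belongs to $\Lambda^{a+1}$. It differs from $\Psi(x,J(x))$ by
$D_J\Psi(0,J(0))R+O\big((|x|+\|R\|)\|R\|\big)$.
\end{proof}

{\bf Two invariant sections.} Fix $p$. Let $G=Sp(E(p))$ and $L=L_p$, let
$G^0$ be the centralizer of $\delta$, and let $G^\pm=\exp\g^\pm$, where
$\g^\pm=\bigoplus_{\pm\mu>0}\g_\mu$. For $z$ near $p$, we use $I$ to
view a transport $h:E(p)\to E(z)$ as an element of $G$. The cosets
$$
\xi(z)=hLG^-\quad\text{and}\quad\eta(z)=hLG^+
$$
do not depend on the choice of $h$ and are H\"older in $z$. They are
equivariant under $D\fl^t$ and are interchanged by the flip.

\begin{lemma}\label{leafwise}
The section $\xi$ is uniformly $\Ci$ along $W^{cs}$, and $\eta$ is
uniformly $\Ci$ along $W^{cu}$.
\end{lemma}

\begin{proof}
By equivariance it suffices to consider $\xi$ along $W^s$. The coset
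$hG^-$ is determined by the flag $E_{\le\lambda}(z)$ and the maps
induced by $h$ on the quotients $E_{\le\lambda}/E_{<\lambda}$. For large
$T$, the map $D\fl^{-T}$ contracts the fibers of the flag bundle near
this flag, while $\fl^{-T}$ expands stable leaves. So the flag is
uniformly $\Ci$ along $W^s$ by the $C^r$ section theorem \cite{HPS}.

Hence the quotients at $z$ and $z'\in W^s_{loc}(z)$ can be identified by
maps $\bar I$ that are uniformly smooth in $z'$. Up to a factor in
$\exp(\R\delta)$, the holonomy $H^s_{z,z'}$ induces on each quotient the
limit of $(D_{z'}\fl^n)^{-1}\,\bar I\,D_z\fl^n$. The ratio of two
consecutive terms is the conjugate by the conformal map $D_z\fl^n$ of a
uniformly smooth function of $\fl^nz'$, which equals $\Id$ for $z'=z$.
So this ratio tends to $\Id$ exponentially in each $C^k$ norm, and the
limit is uniformly smooth in $z'$.
\end{proof}

Let $\m$ be the orthogonal complement of $\el$ in $\g_0$. We introduce
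coordinates $\xi=(g,m)\in\g^+\oplus\m$ and
$\eta=(g',m')\in\g^-\oplus\m$ by
$$
\xi=e^ge^mLG^-,\qquad \eta=e^{g'}e^{m'}LG^+ .
$$
They vanish at $p$, and $g$ describes the flag $E_{\le\lambda}$.
Multiplication embeds $G^-\times G^0\times G^+$ as an open subset of
$G$. Let $\gamma(g,g')$ be the $G^0$-component of $e^{-g}e^{g'}$, and
define a smooth $\m$-valued function $\Phi$ near the origin by
$$
e^{\Phi(\xi,\eta)}L=e^{-m}\,\gamma(g,g')\,e^{m'}L .
$$
The cosets $\xi(z)$ and $\eta(z)$ have a common element. Hence
$e^{-m}e^{-g}e^{g'}e^{m'}\in G^-LG^+$, that is,
\begin{equation}\label{constraint}
\Phi(\xi(z),\eta(z))=0\quad\text{for all $z$ near $p$}.
\end{equation}
We have $\gamma(g,0)=\gamma(0,g')=\Id$, and the Campbell--Hausdorff
formula gives
\begin{equation}\label{hessian}
D_\xi D_\eta\Phi(0,0)(X,Y)\equiv-[X,Y] \pmod{\el}
\quad\text{for }X\in\g_\mu,\ Y\in\g_{-\mu},\ \mu>0 .
\end{equation}

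{\bf Rescaling.} Let $g_p$ be the restriction of $g$ to $W^u_{loc}(p)$.
It depends continuously on $p$. We define
$$
w=\sup\{a:\ \text{the family $g_p$, $p\in SM$, belongs to }\Lambda^a\}.
$$
H\"older continuity gives $w>0$.

If $w=\infty$, then along unstable leaves the flag has Taylor expansions
of all orders at all points, with uniform bounds. By the converse of
Taylor's theorem it is uniformly $\Ci$ along $W^u$. A function which is
uniformly $\Ci$ along two transverse continuous foliations with
uniformly smooth leaves is $\Ci$ \cite{J}. So Lemma~\ref{leafwise} shows
that $E^s=E_{\le-1}$ is $\Ci$, and then so is $E^u=\iota E^s$.

From now on we assume that $w<\infty$. Then $g_p\in\Lambda^w$, since
only finitely many monomials have weight less than $w$. We set
$$
\kappa=\min(w,1),\qquad b=w+\kappa,\qquad N=2w+\lambda_l+1 .
$$

\begin{lemma}\label{template}
The restrictions of $\xi$ to $W^u_{loc}(p)$ belong to $\Lambda^w$.
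Moreover, there exist $w'>w$, a nonzero parallel subbundle
$U\subset\g_w$, a constant $C$, and a set $\Omega$ with
$\mathrm{vol}(\Omega)>1/2$ such that the following holds. Let $n\ge0$,
$r=e^{-n}$, and $p_n\in\Omega$. Then for every unit vector $X\in U(p)$
there is a finitely supported signed measure $\nu$ on $W^u_{loc}(p)$, of
total variation at most $C$, which annihilates $\Pol^N$, is supported
where $|x|=O_*(r)$, and satisfies
$$
\int\xi\,d\nu=r^wX+O_*(r^{w'}).
$$
\end{lemma}

\begin{proof}
By invariance of the flag, $g_{p_1}(f_px)$ is a uniformly smooth
function of $x$ and $g_p(x)$. For $x=0$ this function is the linear map
$\Ad A_p$. By Lemma~\ref{calculus}(ii), the component $g^\mu$ of $g$ in
$\g_\mu$ satisfies
\begin{equation}\label{cohom}
g^\mu_{p_1}\circ f_p-\Ad A_p\,g^\mu_p=T_p+R_p,
\qquad T_p\in\Pol^b,\quad R_p(x)=O_*(|x|^b).
\end{equation}
We compare the rates $\mu$ and $w$.

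Suppose that $\mu>w$, and take $w<w'<\min(\mu,b)$. Moving some monomials
from $T_p$ to $R_p$, we get \eqref{cohom} with $w'$ in place of $b$.
Iteration gives
$$
g^\mu_p\equiv(\Ad A^n_p)^{-1}g^\mu_{p_n}\circ f^n_p
-\sum_{j=0}^{n-1}(\Ad A^{j+1}_p)^{-1}R_{p_j}\circ f^j_p
\pmod{\Pol^{w'}} .
$$
By \eqref{growth} we can use this on $B_r$ with an $n$ such that
$e^{-n}=O_*(r)$. Since $\mu>w'$, the right side is then $O_*(r^{w'})$.
So $g^\mu\in\Lambda^{w'}$ by Lemma~\ref{calculus}(i).

Suppose that $\mu\le w$. Let $B\subset E^u(p)$ be the Euclidean ball of
a small fixed radius, so that the maps $f_p^{-1}$ send $B$ into $B$. On
$B$ we set
$$
\Theta_p=g^\mu_p-\sum_{j\ge1}\Ad A^{j-1}_{p_{1-j}}\,
R_{p_{-j}}\circ f_p^{-j}.
$$
Since $\mu<b$, the series converges and its sum is $O_*(|x|^b)$. Thus
$\Theta\in\Lambda^w$. By \eqref{cohom} we have
$\Theta_{p_1}\circ f_p-\Ad A_p\,\Theta_p=T_p$, and hence
\begin{equation}\label{selfsim}
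\Theta_p\equiv\Ad A^n_{p_{-n}}\,\Theta_{p_{-n}}\circ f_p^{-n}
\pmod{\Pol^b}\quad\text{on $B$, for all }n\ge0 .
\end{equation}
So the distance from $\Theta_p$ to $\Pol^b$ on $B$ is
$e^{\mu n}O_*(e^{-wn})$. If $\mu<w$, letting $n\to\infty$ gives
$\Theta_p\in\Pol^b$, and so $g^\mu\in\Lambda^b$.

By \eqref{constraint} we have $e^mL=\gamma(g,g')e^{m'}L$, and $g'$, $m'$
are smooth on $W^u_{loc}(p)$. So on this leaf $m$ is a smooth function
of $x$ and $g_p(x)$ whose derivative in $g$ vanishes at the origin.
Lemma~\ref{calculus}(ii) gives $m\in\Lambda^b$. We conclude that
$\xi\in\Lambda^w$ and that all components of $\xi$ other than $g^w$
belong to $\Lambda^{w'}$ for some $w'\in(w,b)$. From now on $\Theta$
refers to $\mu=w$.

Consider the linear functionals $\ell$ on $\g_w(p)$ such that
$\ell\circ g^w_p$ agrees with a polynomial up to $O(|x|^c)$ for some
$c>w$. No uniformity in $p$ is required here. These functionals form a
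linear space, and we let $U(p)$ be its annihilator. The family $U(p)$ is
measurable. It is flow invariant, by \eqref{size} and because
\eqref{cohom} holds with any fixed $\fl^t$ in place of $f_p$.

We claim that for almost every $p$
\begin{equation}\label{span}
U(p)=\Big\{\int\Theta_p\,d\nu:\ \nu\text{ is finitely supported in $B$
and annihilates }\Pol^N\Big\}.
\end{equation}
By duality, we need to show that $\ell\circ\Theta_p\in\Pol^N$ if and
only if $\ell$ annihilates $U(p)$. The ``only if'' part follows from
the definition of $U$. For the other part, let $\Omega_j$ be the set of
$p$ such that, for all unit functionals $\ell$ annihilating $U(p)$, the
function $\ell\circ\Theta_p$ is within $j|x|^{w+1/j}$ of an element of
$\Pol^b$ on $B$. These sets cover $SM$. So for almost every $p$ there is
$j$ such that $p_{-n}\in\Omega_j$ for infinitely many $n$. For these $n$
and for $\ell$ annihilating $U(p)$, \eqref{selfsim} shows that the
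distance from $\ell\circ\Theta_p$ to $\Pol^b$ is $O_*(e^{-n/j})$. This
proves \eqref{span}.

By ergodicity, $U$ has almost everywhere constant dimension $k$. If
$k=0$, then $\Theta_p\in\Pol^b$ for almost every $p$. So the distance
from $g^w_p$ to $\Pol^b$ on $B_r$ is $O_*(r^b)$ for almost every $p$,
and by continuity for every $p$. Then $g_p\in\Lambda^{w'}$, contrary to
the definition of $w$. Hence $k>0$. We apply the invariance principle to
the Dirac measures at the lines $\bigwedge^kU(p)\subset\bigwedge^k\g(p)$.
It shows that $U$ agrees almost everywhere with a parallel subbundle,
which we again call $U$.

For large $C$ there is a set $\Omega$ with $\mathrm{vol}(\Omega)>1/2$ on
which every unit vector of $U$ is represented as in \eqref{span} by a
measure of total variation at most $C$. Let $p_n\in\Omega$, and let
$\nu_0$ represent the unit vector $e^{-wn}\Ad A^n_p\,X\in U(p_n)$. Let
$\nu$ be the image of $\nu_0$ under $f^{-n}_{p_n}$. Then $\nu$
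annihilates $\Pol^N$, and \eqref{growth} controls its support. By
\eqref{selfsim} we have $\int\Theta_p\,d\nu=r^wX$. Since
$\xi-\Theta_p\in\Lambda^{w'}$, the lemma follows.
\end{proof}

{\bf Plaques.} To use \eqref{constraint} we need to extend the estimate
$\xi\in\Lambda^w$ from points to whole stable plaques. Choose uniformly
smooth transversals $\Sigma_p$ to the flow with coordinates
$(u,s)\in E^u(p)\times E^s(p)$, whose axes are $W^u_{loc}(p)$ and
$W^s_{loc}(p)$ in their normal coordinates. The weak stable leaf of
$(x,0)$ meets $\Sigma_p$ in a graph $u=P_x(s)$, and the weak unstable
leaf of $(0,y)$ meets it in a graph $s=Q_y(u)$. We set
$$
\begin{aligned}
J(x)&=(P_x,\xi_x), &\quad \xi_x(s)&=\xi(P_x(s),s),\\
J'(y)&=(Q_y,\eta_y), &\quad \eta_y(u)&=\eta(u,Q_y(u)).
\end{aligned}
$$
For each $x$ and $y$ these are functions on a small ball of fixed
radius. By Lemma~\ref{leafwise} they are uniformly bounded in every
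$C^k$. We note that $P_0=0$, $P_x(0)=x$, $Q_0=0$, and $Q_y(0)=y$.

\begin{lemma}\label{plaques}
For every $k$, the $C^k$-valued functions $J$ and $J'$ belong to
$\Lambda^w$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $J$. If $J\in\Lambda^a$ with values
in $C^0$, then the same holds with values in each $C^k$. Indeed,
$J-\Pi_rJ$ on $B_r$ is $O_*(r^a)$ in $C^0$ and bounded in every $C^j$,
so by the interpolation inequalities it is $O_*(r^a)$ in $C^k$. By
H\"older continuity, $J\in\Lambda^a$ for some $a>0$. We show that if
$a<w$, then $J\in\Lambda^{a'}$ with $a'=\min(w,\,a+\min(a,1))$, after
shrinking the ball. Finitely many such steps prove the lemma.

Let $z=(u,s)$ be the intersection of the graphs of $P_x$ and $Q_y$. We
apply the first statement of Lemma~\ref{template} at the point $(0,y)$
and move from $W^u_{loc}(0,y)$ to the graph of $Q_y$ along the flow. By
\eqref{size}, $\xi(z)$ agrees up to $O_*(|x|^w)$ with a uniformly smooth
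function of $u$, which depends on $y$. The slope $DP_x(s)$ is a smooth
function of $z$ and $E^s(z)$, and hence of $z$ and $\xi(z)$. So there
are uniformly smooth functions $T_y$ such that
\begin{equation}\label{approx}
\big(DP_x(s),\,\xi_x(s)\big)-T_y(P_x(s))=O_*(|x|^w).
\end{equation}

Here $s$ is the solution of $s=Q_y(P_x(s))$. So the left side of
\eqref{approx} is $\Psi_y(J(x))$, where $\Psi_y$ is a uniformly
$C^{k-1}$ function on a neighborhood of $J(0)$ in $C^k$. Since $P_0=0$,
its derivative at $J(0)$ sends $J(x)$ to
$$
\big(DP_x(y),\,\xi_x(y)\big)+M_y\,P_x(y),
$$
where $M_y$ are uniformly bounded linear maps. We take $k$ large. By
\eqref{approx} and Lemma~\ref{calculus}(ii), this expression belongs to
$\Lambda^{a'}$ as a function of $x$, uniformly in $y$.

Let $(\hat P,\hat\xi)=J-\Pi_rJ$, where $\Pi_r$ is the interpolation by
$\Pol^{a'}$ in the variable $x$. It commutes with $M_y$ and with
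differentiation in $y$. So for $x\in B_r$ and all $y$
$$
\|D\hat P_x(y)\|+\|\hat\xi_x(y)\|\le C\|\hat P_x(y)\|+O_*(r^{a'}).
$$
Also $\hat P_x(0)=O_*(r^{a'})$, since $P_x(0)=x$. Gronwall's inequality
along rays in $y$ gives $\hat P_x(y)=O_*(r^{a'})$, and then
$\hat\xi_x(y)=O_*(r^{a'})$. Thus $J\in\Lambda^{a'}$ by
Lemma~\ref{calculus}(i).
\end{proof}

{\bf The bracket relation.} Let $n$ be large and $r=e^{-n}$. Since
$\mathrm{vol}(\Omega)>1/2$, there is a point $p$ with $p_n\in\Omega$ and
$p_{-n}\in\iota\Omega$. Let $X\in U(p)$ and $Y\in U'(p)$ be unit
vectors. Lemma~\ref{template} and its flip give measures $\nu$ on
$W^u_{loc}(p)$ and $\nu'$ on $W^s_{loc}(p)$ such that
\begin{equation}\label{averages}
\int\xi\,d\nu=r^wX+O_*(r^{w'}),\qquad
\int\eta\,d\nu'=r^wY+O_*(r^{w'}).
\end{equation}

Fix $k>N+3$. For pairs of $C^k$ functions $(P,\bar\xi)$ near $J(0)$ and
$(Q,\bar\eta)$ near $J'(0)$ we define
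$$
\Psi\big((P,\bar\xi),(Q,\bar\eta)\big)=\Phi(\bar\xi(s),\bar\eta(u)),
\quad\text{where }u=P(s),\ s=Q(u).
$$
This function is uniformly $C^{k-1}$, and $\Psi(J(x),J'(y))=0$ by
\eqref{constraint}. Let $\beta$ be the bilinear map
$D_1D_2\Psi(J(0),J'(0))$. Using Lemma~\ref{plaques} we write $J=T+R$ and
$J'=T'+R'$, where $T,T'\in\Pol^w$ and the remainders are $O_*(r^w)$ on
the supports of $\nu$ and $\nu'$. There Taylor's formula for a mixed
difference gives
$$
\Psi(J,J')-\Psi(J,T')-\Psi(T,J')+\Psi(T,T')
=\beta(R,R')+O_*(r^{2w+\kappa}).
$$
We integrate this against $\nu\times\nu'$. The first term on the left is
zero. Each of the other three is uniformly $C^{k-1}$ in at least one of
the variables $x$, $y$, so its integral is $O_*(r^N)$. Since $\nu$ and
$\nu'$ annihilate $T$ and $T'$, we obtain
\begin{equation}\label{mixed}
\beta\Big(\int J\,d\nu,\int J'\,d\nu'\Big)=O_*(r^{2w+\kappa}).
\end{equation}

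As $N>\lambda_l$, we have $\int P_x(0)\,d\nu=\int x\,d\nu=0$, and
similarly $\int Q_y(0)\,d\nu'=0$. So if we vary $J(0)$ and $J'(0)$ in
the two directions appearing in \eqref{mixed}, the graphs still
intersect at the origin. Hence the left side of \eqref{mixed} equals
$$
D_\xi D_\eta\Phi(0,0)\Big(\int\xi\,d\nu,\int\eta\,d\nu'\Big).
$$
Using \eqref{averages} and \eqref{hessian} and dividing by $r^{2w}$, we
get
$$
\mathrm{dist}\big([X,Y],\el(p)\big)=O_*(r^{w'-w})+O_*(r^\kappa).
$$
The maximum of the left side over unit vectors $X$ and $Y$ does not
depend on $p$, because $U$, $U'$, $\el$, and the metric are parallel.
Letting $n\to\infty$ we obtain \eqref{bracket}. \qed

\subsection{Proof of Proposition \ref{algebra}}
Suppose that such a bundle $U$ exists. Since $U$ and $U'$ are parallel
and lie in eigenspaces of $\mathrm{ad}\,\delta$, they are normalized by
$\el$. Let $\h^+$ and $\h^-$ be the Lie algebras generated by $U$ and
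$U'$. By \eqref{bracket} and the Jacobi identity,
$$
\h=\h^-\oplus\el\oplus\h^+
$$
is a bundle of Lie subalgebras of $\g$. It is parallel and flip
invariant, and its components of weights $-w$, $0$, $w$ are $U'$, $\el$,
$U$.

The ideal $[\h,\mathrm{rad}\,\h]$ consists of nilpotent operators, so it
vanishes by Proposition~\ref{flip}(ii). Hence $[\h,\h]$ is semisimple,
and it contains $U=[\delta,U]$. Let $0\ne X\in U(v)$. By the graded form
of the Jacobson--Morozov theorem, there is $Y\in U'(v)$ such that $X$,
$[X,Y]$, $Y$ form an $\mathfrak{sl}_2$-triple.

The operator $[X,Y]$ has integer eigenvalues on $E(v)$. As an element of
$\el(v)$, it is the sum of a multiple of $\delta$ and a skew-symmetric
operator commuting with $\delta$. The latter must vanish, so
$[X,Y]=2\delta/w$. Since $\delta$ is invertible, the
$\mathfrak{sl}_2$-module $E(v)$ has no zero weight, and so all its
weights are odd. Recalling that $\lambda_1=1$, we obtain
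$$
w=2,\qquad [X,Y]=\delta,\qquad \lambda_i=2i-1 .
$$
The element $Y$ is the only solution in $U'(v)$ of the linear equation
$[X,Y]=\delta$, so it depends continuously on $X$.

Next we determine how the flip acts on these triples. Let
$\theta_X=\exp\frac\pi2(X-Y)$. This symplectic map interchanges $E^u$
and $E^s$, and $\theta_X^2=-\Id$ since all weights are odd. So
$$
q_X(a,a')=\omega(a,\theta_Xa')
$$
is a nondegenerate symmetric form on $E^u(v)$. Its signature $\sigma(X)$
is locally constant in $X$, and it is nonzero since $d$ is odd. Also
$\theta_{-X}=-\theta_X$, so $\sigma(-X)=-\sigma(X)$. Hence
$U(v)\setminus\{0\}$ is disconnected. Thus $U$ is a line bundle, and it
has a continuous section $X(v)$ with $\sigma(X(v))>0$.

For a triple $X,\delta,Y$ at $-v$ we set $X^*=\iota Y\iota\in U(v)$. The
corresponding triple at $v$ is $X^*,\delta,\iota X\iota$. Therefore
$$
X^{**}=X,\qquad (cX)^*=c^{-1}X^*,\qquad
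\theta_{X^*}=-\iota\,\theta_X\,\iota .
$$
Since $\iota$ changes the sign of $\omega$, for $a,a'\in E^u(-v)$ we
have
$$
q_{X^*}(\theta_{X^*}\iota a,\,\theta_{X^*}\iota a')
=\omega(\iota a,\theta_{X^*}\iota a')
=-\omega(\iota a,\iota\theta_Xa')=q_X(a,a').
$$
So $\sigma(X^*)=\sigma(X)$, and hence $X(-v)^*=c(v)X(v)$ with $c(v)>0$.
Applying $*$ once more we see that $c(-v)=c(v)$. Replacing $X$ by
$\sqrt c\,X$, we may therefore assume that
$$
\iota\,Y(-v)\,\iota=X(v)\quad\text{for all }v .
$$

Let $\lambda=\lambda_l$. Since $l\ge2$, we have $\lambda\ge3$, and so
$$
W(v)=\{\,a+\lambda^{-1/2}\,Y(v)a:\ a\in E_\lambda(v)\,\}
\subset E_\lambda\oplus E_{\lambda-2}
$$
is a nonzero continuous subbundle of $E^u$. The space $\iota W(-v)$
consists of the vectors $a'+\lambda^{-1/2}X(v)a'$ with
$a'\in E_{-\lambda}(v)$. For $a\in E_\lambda(v)$ we have $Xa=0$ and
hence $XYa=\lambda a$. Since $\omega$ pairs only opposite weights,
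$$
\begin{aligned}
\omega\big(a+\lambda^{-1/2}Ya,\ a'+\lambda^{-1/2}Xa'\big)
&=\omega(a,a')+\lambda^{-1}\omega(Ya,Xa')\\
&=\omega(a,a')-\lambda^{-1}\omega(XYa,a')=0 .
\end{aligned}
$$
This contradicts Proposition \ref{flip}(i). \qed

\begin{thebibliography}{DLVY}

\bibitem[ASV]{ASV} A. Avila, J. Santamaria, M. Viana.
{\em Holonomy invariance: rough regularity and applications to Lyapunov
exponents.} Ast\'erisque 358 (2013), 13--74.

\bibitem[BFL]{BFL} Y. Benoist, P. Foulon, F. Labourie.
{\em Flots d'Anosov \`a distributions stable et instable
diff\'erentiables.} J. Amer. Math. Soc. 5 (1992), 33--74.

\bibitem[BCG]{BCG} G. Besson, G. Courtois, S. Gallot.
{\em Entropies et rigidit\'es des espaces localement sym\'etriques de
courbure strictement n\'egative.} Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BG]{BG} J. Bochi, N. Gourmelon.
{\em Some characterizations of domination.}
Math. Z. 263 (2009), 221--231.

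\bibitem[Bo]{Bo} R. Bowen.
{\em Symbolic dynamics for hyperbolic flows.}
Amer. J. Math. 95 (1973), 429--460.

\bibitem[BrG]{BrG} M. Brin, M. Gromov.
{\em On the ergodicity of frame flows.} Invent. Math. 60 (1980), 1--7.

\bibitem[B1]{B1} C. Butler.
{\em Rigidity of equality of Lyapunov exponents for geodesic flows.}
J. Differential Geom. 109 (2018), 39--79.

\bibitem[B2]{B2} C. Butler.
{\em Characterizing symmetric spaces by their Lyapunov spectra.}
arXiv:1709.08066.

\bibitem[DLVY]{DLVY} J. De Simoi, M. Leguil, K. Vinhage, Y. Yang.
{\em Entropy rigidity for 3D conservative Anosov flows and dispersing
billiards.} Geom. Funct. Anal. 30 (2020), 1337--1369.

\bibitem[DG]{DG} J. DeWitt, A. Gogolev.
{\em Dominated splitting from constant periodic data and global rigidity
of Anosov automorphisms.} Geom. Funct. Anal. 34 (2024), 1370--1398.

\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya.
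{\em Local rigidity for Anosov automorphisms.} With an appendix by
R. de la Llave. Math. Res. Lett. 18 (2011), 843--858.

\bibitem[GK]{GK} M. Guysinsky, A. Katok.
{\em Normal forms and invariant geometric structures for dynamical
systems with invariant contracting foliations.}
Math. Res. Lett. 5 (1998), 149--163.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub.
{\em Invariant manifolds.} Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HK]{HK} S. Hurder, A. Katok.
{\em Differentiability, rigidity and Godbillon--Vey classes for Anosov
flows.} Publ. Math. IH\'ES 72 (1990), 5--61.

\bibitem[J]{J} J.-L. Journ\'e.
{\em A regularity lemma for functions of several variables.}
Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem[K1]{K1} B. Kalinin.
{\em Liv\v{s}ic theorem for matrix cocycles.}
Ann. of Math. 173 (2011), 1025--1042.

\bibitem[K2]{K2} B. Kalinin.
{\em Non-stationary normal forms for contracting extensions.}
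In: A Vision for Dynamics in the 21st Century, Cambridge Univ. Press,
2024.

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya.
{\em Cocycles with one exponent over partially hyperbolic systems.}
Geom. Dedicata 167 (2013), 167--188.

\bibitem[KK]{KK} A. Katok, A. Kononenko.
{\em Cocycles' stability for partially hyperbolic systems.}
Math. Res. Lett. 3 (1996), 191--210.

\bibitem[O]{O} OpenAI.
{\em Entropy equality and local symmetry in negative curvature.}
Preprint, September 2026, {\tt github.com/openai/math}.

\bibitem[TZ]{TZ} M. Tsujii, Z. Zhang.
{\em Smooth mixing Anosov flows in dimension three are exponentially
mixing.} Ann. of Math. 197 (2023), 65--158.

\bibitem[Z]{Z} R. Zimmer.
{\em Ergodic theory and semisimple groups.} Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
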